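# Zariski factorization for noncommutative surfaces and the automorphisms of their function skew fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isomorphism between the function skew fields of two noncommutative rational or ruled surfaces, not finite over their centres, is a composite of blowups and blowdowns, up to an inner automorphism. We deduce generators for the automorphism groups of the Weyl skew field and of the skew field of the quantum plane, and a Noether–Castelnuovo theorem for Sklyanin planes. We also compute the outer automorphism groups in higher genus.

## 1. Introduction

Let $k$ be an algebraically closed field. All homomorphisms and functors are $k$-linear. A *surface* is an iterated Van den Bergh blowup of a noncommutative plane or ruled surface, in the sense of Rains [R], that is not finite over its centre. A surface $X$ has a function skew field $D(X)$.

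In characteristic zero, every skew field on Artin's conjectural list [Ar] that is infinite over its centre arises in this way. These are the Sklyanin skew fields and the skew fields $k(C)(t;\sigma)$ and $k(C)(\partial)$, where $C$ is a curve and $\sigma$ has infinite order.

### Previous results

Van den Bergh constructed blowups and ruled surfaces [V1, V2]. Quadratic transformations of Sklyanin planes were announced in [SV] and constructed in [PV] and [RSS2]. Rains [R] established the standard birational constructions for all surfaces, and compared any two ways of blowing down one given surface.

These results construct birational maps, or analyse maps already known to come from blowups. They do not say whether an arbitrary isomorphism of skew fields is geometric. Rogalski, Sierra and Stafford pointed out the lack of a noncommutative version of Zariski's factorization theorem [RSS1, after Theorem 1.6].

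The question was open even for automorphisms of $D_q=k_q(x,y)$.

- Alev and Dumas [AD] determined the automorphisms of a completion of $D_q$.
- Artamonov and Cohn [AC] wrote every endomorphism of $D_q$ as a product of elementary automorphisms and conjugation by a Laurent series.
- Fryer [Fr] showed that these conjugations need not be inner, or even surjective, and recorded the description of $\operatorname{Aut}D_q$ as open.

I know of no earlier description for the Weyl or Sklyanin skew fields.

### New results

**Theorem A (factorization).** *Let $X,X'$ be surfaces and $\varphi:D(X')\to D(X)$ an isomorphism. There are iterated blowups $\widetilde X\to X$ and $\widetilde X'\to X'$ and an equivalence $\operatorname{qcoh}\widetilde X'\simeq\operatorname{qcoh}\widetilde X$ that induces $\varphi$ up to an inner automorphism.*

**Theorem B (Cremona groups).**

1. *Let $D_q=k_q(x,y)$, where $yx=qxy$ and $q$ is not a root of unity. Then $\operatorname{Aut}D_q$ is generated by the inner automorphisms and the maps*
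$$(x,y)\mapsto(x,h(x)y),\qquad (x,y)\mapsto(h(y)x,y),$$
*with $h$ a nonzero rational function.*
2. *Let $\operatorname{char}k=0$ and let $D_1=k(x)(\partial)$ be the Weyl skew field. Then $\operatorname{Aut}D_1$ is generated by the inner automorphisms and the maps*
$$(x,\partial)\mapsto(x,\partial+h(x)),\qquad (x,\partial)\mapsto(\partial,-x),\qquad (x,\partial)\mapsto(x^{-1},-x^2\partial),$$
*with $h$ a rational function.*
3. *Every isomorphism between the function skew fields of two Sklyanin planes (planes whose curve of points is a smooth cubic) is a composite of quadratic transformations, equivalences of planes and inner automorphisms.*
4. *Let $K=k(C)$ have positive genus. If $\operatorname{char}k=0$, then*
$$\operatorname{Out}K(\partial)\cong(\Omega_{K/k}/d\log K^\times)\rtimes\operatorname{Aut}C .$$
*If $\sigma\in\operatorname{Aut}C$ has infinite order and $\Gamma$ is the normalizer of $\langle\sigma\rangle$, then*
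$$\operatorname{Out}K(t;\sigma)\cong\bigl(K^\times/\{u/\sigma(u)\}\bigr)\rtimes(\Gamma/\langle\sigma\rangle).$$

Part (1) is the noncommutative counterpart of Blanc's theorem on symplectic birational maps [Bl].

Both theorems rest on an algebraic characterization of rulings. Call $f\in D\setminus k$ a *ruling function* if there is a subring $B$ with $k(f)\subset B\subset D$ such that:

- **(a)** $B$ is simple, satisfies no polynomial identity, and has $D$ as its left and right ring of fractions;
- **(b)** for $0\ne u\in B$, the spaces $B/Bu$ and $B/uB$ are finite-dimensional over $k(f)$, and $k(f)\,u\,k(f)$ is finite-dimensional over $k(f)$ on both sides.

For example, $x\in D_q$ is a ruling function, with $B=k(x)[y^{\pm1}]$.

**Theorem C.** *An element of $D(X)$ is a ruling function if and only if it is conjugate to a nonconstant function on a base curve of a ruling of some iterated blowup of $X$.*

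The proof has two main steps. In §3 we attach a pencil to any $f\in D\setminus k$ and remove its base points. All points of $X$ lie on one curve, so the resulting class $\Delta$ can still have $\Delta^2>0$. In §4 we realize $\Delta^2$ as the rank of a chain of $k(f)$-sub-bimodules of $D$, and show that this chain is self-dual. For a ruling function the chain stabilizes upwards modulo torsion. By duality it stabilizes downwards, and this forces $\Delta^2=0$.

The minimization in §3 is modelled on the classical elimination of base points and resembles Willis's tidying procedure [W]. The numerical reduction in §5 is Noether's method, in the form used in [R]. We do not address whether Artin's list is complete.

## 2. Background

### 2.1. Facts from [R]

"Sheaf" means coherent sheaf unless we say otherwise.

**(F1)** [R, §4, Lemma 7.2, proof of Prop. 11.1]. The category $\operatorname{qcoh}X$ is locally noetherian. The category $D^b(\operatorname{coh}X)$ consists of the perfect modules over a smooth and proper dg algebra. Its Serre functor is $\theta[2]$, with $\theta$ an autoequivalence of $\operatorname{qcoh}X$.

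There is a natural transformation $g:\theta\to\mathrm{id}$ with $\theta g=g\theta$. The sheaves on which $g$ vanishes are the sheaves on a commutative projective curve $Q$. Put $E|_Q=\operatorname{coker}g_E$. The derived restriction of $E$ to $Q$ is a perfect complex of rank $\operatorname{rk}E$, with cohomology $\ker g_E$ and $E|_Q$.

**(F2)** [R, §7]. Sheaves have additive invariants $\operatorname{rk}\ge0$, $c_1\in\operatorname{NS}(X)$ and $\chi$. A sheaf whose three invariants vanish is zero. The lattice $\operatorname{NS}(X)$ has signature $(1,*)$. If $\operatorname{rk}T=0$, then $c_1(\theta T)=c_1(T)$ and
$$\chi(E,T)=\operatorname{rk}(E)\chi(T)-c_1(E)\cdot c_1(T),\qquad \chi(\theta T)=\chi(T)-c_1(T)\cdot Q .$$
Sheaves with $\operatorname{rk}=c_1=0$ are called *zero-dimensional*. They have length $\chi$, and their composition factors are point sheaves $\mathcal O_p$ with $p\in Q$ (proof of [R, Prop. 7.25]). This last fact uses that $X$ is not finite over its centre.

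**(F3)** [R, §§7, 9]. A class is *effective* if it is $c_1$ of a sheaf of rank zero. It is *nef* if it meets all effective classes nonnegatively. There is a class $H$ that is positive on all nonzero effective classes. A component of $Q$ of nonnegative square is nef (proof of [R, Thm. 9.2]).

**(F4)** [R, §5, 7.22, 10.13–10.15]. Line bundles are torsion-free of rank one and generate $\operatorname{coh}X$. They do not depend on the presentation of $X$ as a blowup. Twisting by a line bundle is an equivalence onto another surface, compatible with blowing down.

On torsion-free sheaves of rank one with fixed $c_1$, the function $\chi$ is bounded above. On a rational surface the line bundles are the torsion-free sheaves $I$ of rank one with $\chi(I,I)=1$, and they are determined by $c_1$.

**(F5)** [V1], [R, 4.10–4.18, 4.25, §7]. Let $\alpha:\widetilde X\to X$ be the blowup at $p\in Q$. It depends only on the category and the point. Define $\tau$ by $\theta\mathcal O_{\tau p}=\mathcal O_p$.

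The functor $\alpha_*$ has cohomological dimension at most one, and $R\alpha_*L\alpha^*=\mathrm{id}$. Both derived functors preserve rank. The sheaves killed by $R\alpha_*$ are sums of copies of the exceptional sheaf $\mathcal O_e(-1)$, and
$$\alpha^*\mathcal O_{\tau p}=\mathcal O_e,\qquad R\mathrm{Hom}(\mathcal O_e(-1),L\alpha^*E)=R\mathrm{Hom}(\mathcal O_{\tau p},E)[1].\tag{2.1}$$
We have $\operatorname{NS}(\widetilde X)=\operatorname{NS}(X)\oplus\mathbb Ze$, with $e=c_1(\mathcal O_e)$ and $c_1(L\alpha^*E)=c_1(E)$. Nef classes remain nef on $\widetilde X$. Blowups at points in different $\tau$-orbits commute.

**(F6)** [R, 4.30, 4.33, 7.14, §8]. A *blowdown structure* is a presentation $X=X_m\to\dots\to X_0$ as an iterated blowup of a ruled surface. Every surface other than a plane has one. It gives a basis $s,F,e_1,\dots,e_m$ of $\operatorname{NS}(X)$ with the usual intersection form. The structure is *even* if $s^2=0$ and *odd* if $s^2=-1$.

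The fibre class $F$ is nef, and $e_i$ and $F-e_i$ are effective. The curve $Q$, with the classes of its components, is an anticanonical curve on a commutative surface with the same basis. For an even structure over a curve of genus $\gamma$,
$$Q=2s+(2-2\gamma)F-\textstyle\sum e_i .$$

If $m\ge1$, an elementary transformation changes the parity. The *simple roots* are the classes $e_i-e_{i+1}$ and $F-e_1-e_2$, together with $s-F$ (even) or $s-e_1$ (odd) when $\gamma=0$. Reflection in an ineffective simple root gives another blowdown structure. Any two structures of the same parity are connected by such reflections. Elementary transformations and reflections in roots orthogonal to $F$ preserve the functor $\rho_0^*$ of §2.3.

### 2.2. The function skew field

By (F4), the quotient of $\operatorname{qcoh}X$ by the unions of rank-zero sheaves is semisimple, with unique simple object $\mathcal O_X$. Let $\mathcal D$ be the image of this object under the section functor. It is the torsion-free quasicoherent sheaf of rational functions, and $D=D(X)=\operatorname{End}\mathcal D$.

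A *lattice* is a nonzero coherent subsheaf of $\mathcal D$. Any two lattices have nonzero intersection. For nonzero quasicoherent subsheaves $I,J\subset\mathcal D$,
$$\operatorname{Hom}(I,J)=\{w\in D:wI\subset J\}.$$
The map $g_{\mathcal D}$ is invertible and commutes with $D$. We use it to regard every $\theta^nJ$ as a subsheaf of $\mathcal D$. By (F5), $\alpha^*$ identifies $D(X)$ with $D(\widetilde X)$.

### 2.3. Ruled surfaces

We use the description in [R, §§2, 4]. A ruled surface is given by smooth projective *base curves* $C_0,C_1$ and a sheaf bimodule $\mathcal E$ of rank two on each side. This bimodule is the direct image of an invertible sheaf on the horizontal part $\widehat Q$ of $Q$, which is a double cover of both curves.

There are fully faithful functors $\rho_l^*:D^b(C_{l\bmod 2})\to D^b(X)$ for $l\in\mathbb Z$, with right adjoints of cohomological dimension one. The line bundles are the sheaves $\rho_l^*\mathcal L$. They have $c_1\cdot F=-l$, and
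$$\operatorname{Hom}(\rho_1^*\mathcal L_1,\rho_0^*\mathcal L_0)=H^0(\mathcal L_0\otimes\mathcal E\otimes\mathcal L_1^{-1}).$$
We keep the notation $\rho_l^*$ after pulling back to a blowup. Shifting $l$ by one gives an equivalent ruled surface with $C_0$ and $C_1$ interchanged.

Embedding each $\rho_l^*\mathcal O$ in $\mathcal D$ embeds the function field $K_l$ of its base curve in $D$. Up to conjugacy, $K_l$ depends only on $l\bmod 2$. It also embeds the generic stalk $S$ of Van den Bergh's sheaf $\mathbb Z$-algebra. Here $S_{l,l+n}$ has dimension $n+1$ on each side, and $V=S_{01}$ is the generic stalk of $\mathcal E$.

Let $\epsilon$ be the central element of degree two that cuts out $\widehat Q$, and put $B=\bigcup_nS_{0,2n}\epsilon^{-n}\subset D$. There are three types.

* *Differential type* ($\widehat Q$ nonreduced, $\operatorname{char}k=0$). Here $B=K_0[\partial]$ and $V\cong K_0+K_0\partial$.
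* *Difference type* ($\widehat Q$ reducible). Here $B=K_0[t^{\pm1};\sigma]$, with $\sigma$ of infinite order, and $V\cong K_0+K_0t$.
* *Symmetric type* ($\widehat Q$ integral). The field $L=k(\widehat Q)$ has involutions $s_0,s_1$, with fixed fields $K_0,K_1$ and traces $\operatorname{Tr}_0,\operatorname{Tr}_1$. The product $s_1s_0$ has infinite order, and $M_2(B)\cong L\rtimes\langle s_0,s_1\rangle$.

In the symmetric type, $V\cong L$ and $S_{12}\cong L$ consist of the operators $\operatorname{Tr}_0(v\,\cdot):K_1\to K_0$ and $\operatorname{Tr}_1(w\,\cdot):K_0\to K_1$. Hence
$$B=K_0\oplus\bigoplus_{n\ge1}B_n,\qquad B_n=\{\kappa\mapsto\operatorname{Tr}_0(a\,(s_1s_0)^n\kappa):a\in L\}.$$
The $B_n$ are pairwise nonisomorphic simple $K_0$-bimodules of dimension two. With $B_0=K_0$, we have $B_mB_n\subset B_{m+n}+B_{|m-n|}$.

We record some consequences of these descriptions.

- The ring $B$ is simple and satisfies no polynomial identity. The $K_0$-bimodule $B$ determines the type.
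- The centralizer in $B$ of any $f\in K_0\setminus k$ is $K_0$.
- In the first two types $V$ has a one-dimensional sub-bimodule, so $K_1$ is conjugate to $K_0$.
- If $0\neq u\in S_{0,2n}\epsilon^{-n}$, counting dimensions shows that $Bu$ and $uB$ have codimension at most $2n$ over $K_0$. In particular $B$ is Ore.
- Since line bundles generate, $D$ is the ring of fractions of $B$.
- The algebra $S$ is generated in degree one, and its quadratic relation expresses ratios in $S_{12}$ through ratios in $V$. So $D$ is generated by $K_0$ and the ratios $vw^{-1}$ with $v,w\in V\setminus0$.

Thus every nonconstant element of $K_0$, and by shifting every nonconstant element of $K_1$, is a ruling function. This is the easy half of Theorem C.

## 3. Elimination of base points

Fix $f\in D\setminus k$. It is transcendental over $k$.

A *pencil* for $f$ is a sequence of lattices $(I_j)_{j\ge0}$ with $I_j+fI_j\subset I_{j+1}$ such that
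$$0\to I_{j-1}\xrightarrow{(f,-1)}I_j\oplus I_j\xrightarrow{(1,f)}I_{j+1}\to0\tag{3.1}$$
is exact for $j\ge1$. Its *class* is $\Delta=c_1(I_1/I_0)$. It is *free* if it extends to a sequence indexed by $\mathbb Z$ with (3.1) exact for all $j$.

The numerical invariants of $I_j$ are affine functions of $j$. It follows that the sequence
$$0\to I_j\otimes k[\mu]_{<n}\xrightarrow{f-\mu}I_{j+1}\otimes k[\mu]_{\le n}\xrightarrow{\mu\mapsto f}I_{j+1+n}\to0\tag{3.2}$$
is exact. Indeed, it is clearly exact at both ends, and its middle homology has zero invariants.

Extend any pencil backwards by $I_{j-1}=I_j\cap f^{-1}I_j$, and put
$$Z_j=I_{j+1}/(I_j+fI_j).$$
Then $Z_j=0$ for $j\ge1$, and the pencil is free exactly when all $Z_j$ vanish.

Write $\Delta'\le\Delta$ if $\Delta-\Delta'$ meets every nef class nonnegatively. Write $\Delta'<\Delta$ if in addition $H\cdot\Delta'<H\cdot\Delta$.

**Lemma 3.1.** *For a lattice $J$, put $J_n=J+fJ+\dots+f^nJ$. A tail of $(J_n)$ is a pencil of class $\le c_1(J_1/J_0)$. The class of any pencil is effective and nonzero.*

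*Proof.* The maps $f:J_n/J_{n-1}\to J_{n+1}/J_n$ are surjective. By noetherianity they are eventually bijective, which gives the first claim.

If a pencil had $\Delta=0$, then $\chi(I_j)$ would be a nondecreasing affine function, bounded above by (F4). So $I_1=I_0$. Then $f$ would lie in the finite-dimensional algebra $\operatorname{End}I_0$, which is impossible. ∎

**Lemma 3.2.** *Let $T$ be a sheaf with $\operatorname{Hom}(Z_r,T)=0$ for all $r$. For each $j$, composition with $f-c$ is an injection $\operatorname{Hom}(I_{j+1},T)\to\operatorname{Hom}(I_j,T)$ for all but finitely many $c\in k$. If $\operatorname{rk}T=0$, then $\Delta\cdot c_1(T)\ge0$.*

*Proof.* If injectivity fails for infinitely many $c$, this pencil of linear maps has a nonzero polynomial kernel vector $\sum_{i=0}^n\psi_i\lambda^i$. Thus $\psi_if=\psi_{i-1}$ on $I_j$, where $\psi_{-1}=\psi_{n+1}=0$. Descending induction on $i$ shows that every $\psi_i$ vanishes on $I_{j-n}$.

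Suppose all $\psi_i$ vanish on $I_r$, with $r\le j$. Then they vanish on $fI_r$. On $I_{r+1}$ they therefore factor through $Z_r$, and so vanish. Hence all $\psi_i=0$, a contradiction.

So $\dim\operatorname{Hom}(I_j,T)$ is nonincreasing in $j$. If $\operatorname{rk}T=0$, then $\operatorname{Ext}^2(I_j,T)=\operatorname{Hom}(T,\theta I_j)^*=0$. Therefore $\chi(I_j,T)=\chi(I_0,T)-j\,\Delta\cdot c_1(T)$ is bounded above as $j\to\infty$. ∎

**Lemma 3.3.** *If $f$ has a pencil of class $\Delta$ on $X$, it has one on $X$ of nef class $\Delta'\le\Delta$.*

*Proof.* Choose a pencil of class $\Delta'\le\Delta$ with $H\cdot\Delta'$ minimal. Suppose some $c_1(Z_j)\neq0$, and take the largest such $j$. Then $c_1(I_{j+1}/I_j)=\Delta'$. Lemma 3.1, applied to $I_j$, gives a pencil of class $\le\Delta'-c_1(Z_j)$, contradicting minimality.

So all $Z_j$ are zero-dimensional. Every effective class is represented by a sheaf $T$ without zero-dimensional subsheaves, and Lemma 3.2 applies to $T$. ∎

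**Lemma 3.4.** *If a pencil of class $\Delta$ is not free, then $f$ has a pencil of class $<\Delta$ on $X$ or on a one-point blowup of $X$.*

*Proof.* Reindex so that $Z=Z_0\ne0$ and $Z_j=0$ for $j\geq1$. Put $J_n=I_0+\dots+f^nI_0$. By (3.2), $I_n$ is a quotient of $I_1\otimes k[\mu]_{<n}$ by relations that lie in $J_1\otimes k[\mu]_{<n}$. The latter sheaf maps onto $J_n$. Hence
$$I_n/J_n\cong Z^{\oplus n}.$$
If $c_1(Z)\ne0$, a tail of $(J_n)$ has class $\Delta-c_1(Z)$, and we are done.

Otherwise $Z$ has a quotient $\mathcal O_{\tau p}$. Let $\alpha$ be the blowup at $p$. We first check that $L_i\alpha^*I=0$ for every lattice $I$ and every $i\geq1$.

Write $E_i=L_i\alpha^*I$. From $R\alpha_*L\alpha^*I=I$ we get
$$\alpha_*E_i=0\ \ (i\ge1),\qquad R^1\alpha_*E_i=0\ \ (i\ge2),\qquad R^1\alpha_*E_1\subset I .$$
Since $0\le\operatorname{rk}E_1=-\operatorname{rk}R^1\alpha_*E_1$, the last subsheaf has rank zero and so vanishes. Thus each $E_i$ with $i\geq1$ is a sum of copies of $\mathcal O_e(-1)$. The largest $i\ge1$ with $E_i\ne0$ would give a nonzero map $\mathcal O_e(-1)[i]\to L\alpha^*I$. By (2.1) such maps form $\operatorname{Ext}^{1-i}(\mathcal O_{\tau p},I)=0$. This proves the claim, so $c_1(\alpha^*I_n)=c_1(I_n)$.

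Let $\widetilde J_n$ be the image of $\alpha^*J_n$ in the sheaf of rational functions on the blowup. Then $\widetilde J_n=\widetilde J_0+\dots+f^n\widetilde J_0$. Moreover $\widetilde J_n$ is a rank-one subquotient of the kernel of the surjection $\alpha^*I_n\to\mathcal O_e^{\oplus n}$. Hence
$$c_1(\widetilde J_n)\le c_1(I_0)+n(\Delta-e).$$
Dividing by $n$ and letting $n\to\infty$ shows that a tail of $(\widetilde J_n)$ has class $\le\Delta-e$. ∎

**Theorem 3.5.** *Every $f\in D\setminus k$ has a free pencil of nef class on some iterated blowup of $X$.*

*Proof.* Consider all pencils of nef class on all iterated blowups. They exist by Lemmas 3.1 and 3.3, and they have $\Delta^2\geq0$. Choose one with $\Delta^2$ minimal. Subject to this, minimize the largest integer dividing $\Delta$.

Suppose it is not free. After at most one more blowup, Lemmas 3.4 and 3.3 give a pencil of nef class $\Delta'<\Delta$. Put $E=\Delta-\Delta'\neq0$. Then
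$$\Delta^2-\Delta'^2=E\cdot\Delta+E\cdot\Delta',$$
and both terms are nonnegative. By minimality both vanish, so $E^2=E\cdot\Delta=0$. The Hodge index theorem makes $E$ proportional to $\Delta$. Thus $\Delta'=c\Delta$ with $0<c<1$, contradicting the second minimality. ∎

## 4. Ruling functions have square zero

**Theorem 4.1.** *A free pencil for a ruling function has $\Delta^2=0$ and $\Delta\cdot Q>0$.*

Fix a free pencil $(I_j)_{j\in\mathbb Z}$ for $f$, and put $K=k(f)$. The ring
$$R=k(\lambda)\otimes_kk(\mu)$$
is a localization of $k(\lambda)[\mu]$, so it is a principal ideal domain. It acts on $D$, with $\mu$ as left and $\lambda$ as right multiplication by $f$. An element $w$ of an $R$-module is torsion exactly when $KwK$ is finite-dimensional over $K$ on one side, equivalently on both.

Put
$$N=\bigcup_{j,\;0\neq p\in k[f]}p^{-1}I_j\subset\mathcal D,\qquad N_c=I_1/(f-c)I_0\quad(c\in k),\qquad N_\infty=I_1/I_0 .$$
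By (3.1), $I_{j+1}/(f-c)I_j\cong N_c$ and $I_{j+1}/I_j\cong N_\infty$ for all $j$. For $n\in\mathbb Z$ define
$$W_n=\{w\in D:\ w\,p\,I_j\subset\theta^{-n}N\text{ for some }j\text{ and some }0\ne p\in k[f]\}.$$
These form an increasing chain of $R$-submodules of $D$. Write $\overline W_n$ for $W_n$ modulo torsion.

### 4.1. Duality

The next proposition holds for any $f$.

**Proposition 4.2.** *Each $W_n$ is a finitely generated $R$-module of rank $\Delta^2$. After interchanging $\lambda$ and $\mu$, the inclusion $\overline W_{-n-1}\to\overline W_{-n}$ is the $R$-linear dual of $\overline W_{n-1}\to\overline W_n$.*

*Proof.* Let $X_R$ be the category of $R$-module objects in $\operatorname{qcoh}X$. The exact functor $-\otimes_kR$ is left adjoint to the forgetful functor. For coherent $E$, the functors $\operatorname{Ext}^i_X(E,-)$ commute with direct sums.

Let $\mathcal N_\lambda$ and $\mathcal N_\mu$ be the cokernels of
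$$f-\lambda,\ f-\mu:\ I_j\otimes R\to I_{j+1}\otimes R .$$
By (3.2) these maps are injective and their cokernels are independent of $j$. Also $\mathcal N_\mu=N\otimes_kk(\lambda)$, with $\mu$ acting as $f$. Put
$$P_n=R\mathrm{Hom}_{X_R}(\mathcal N_\lambda,\theta^{-n}\mathcal N_\mu).$$
This complex is built from the four complexes $R\mathrm{Hom}_X(I_i,\theta^{-n}I_j)\otimes R$ with $i,j\in\{0,1\}$. So it is perfect, and by (F2) its Euler characteristic is $-\Delta^2$.

*Cohomology.* Let
$$U^i=\varinjlim_{j\to-\infty}\operatorname{Ext}^i_X(I_j,\theta^{-n}N),$$
with $f$ acting by precomposition. The presentations of $\mathcal N_\lambda$ give, in the limit, an exact sequence
$$\cdots\to H^i(P_n)\to U^i\otimes k(\lambda)\xrightarrow{f-\lambda}U^i\otimes k(\lambda)\to H^{i+1}(P_n)\to\cdots$$
For any $k[f]$-module $U$, the map $f-\lambda$ on $U\otimes k[\lambda]$ is injective with cokernel $U$. Localizing gives $H^{i+1}(P_n)=U^i\otimes_{k[f]}K$. In particular
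$$H^i(P_n)=0\ \ (i\le0),\qquad H^1(P_n)=U^0K=W_n .$$
The map $P_{n-1}\to P_n$ given by $g$ induces the inclusion $W_{n-1}\subset W_n$.

*Serre duality.* Write $D^b(\operatorname{coh}X)=\operatorname{Perf}\mathcal A$ as in (F1). The objects $E\otimes R$ generate a thick subcategory $\operatorname{Perf}(\mathcal A\otimes R)$ of $D(X_R)$. Its Serre functor relative to $R$ is the base change of that of $\mathcal A$.

This functor is exact and $R$-linear, and it sends $E\otimes R$ naturally to $\theta E[2]\otimes R$. So it sends the cone $\mathcal N_\lambda$ to an object isomorphic to $\theta\mathcal N_\lambda[2]$. Fixing one such isomorphism gives
$$R\mathrm{Hom}_{X_R}(\mathcal N_\lambda,\mathcal M)^\vee\cong R\mathrm{Hom}_{X_R}(\mathcal M,\theta\mathcal N_\lambda)[2],$$
naturally in $\mathcal M\in\operatorname{Perf}(\mathcal A\otimes R)$, where $\vee$ is the derived $R$-dual. Taking $\mathcal M=\theta^{-n}\mathcal N_\mu$, we obtain
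$$P_n^\vee\cong P_{-n-1}^{\rm sw}[2],$$
where sw interchanges $\lambda$ and $\mu$. Since $g$ is natural and $\theta g=g\theta$, the dual of $P_{n-1}\to P_n$ is the map $P_{-n-1}^{\rm sw}[2]\to P_{-n}^{\rm sw}[2]$ given by $g$.

For a perfect complex $P$ over $R$, the module $H^{-i}(P^\vee)$ modulo torsion is naturally $\operatorname{Hom}_R(H^iP,R)$. Taking $i=1$ gives the stated duality. Taking $i\ge2$ shows that $H^i(P_n)$ is torsion. Hence $W_n$ has rank $\Delta^2$. ∎

### 4.2. Finiteness

From now on $f$ is a ruling function, with ring $B$.

**Lemma 4.3.** *The $R$-torsion submodule of $D$ is $B$. Every $R$-submodule of $D$ of finite rank is finitely generated modulo torsion.*

*Proof.* Let $M$ be any $B$-bimodule quotient of $D/B$, and let $x\in M$. By (a), $x$ is killed on each side by a nonzero element of $B$. By (b), $Bx$ is a finite sum $\sum Kx_i$, and each $x_iB$ is a finite sum $\sum x_{ij}K$. So $BxB$ is finitely generated over $R$.

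Suppose $x$ is $R$-torsion. By (b), so is every element of $BxB$. Thus $BxB$ is finite-dimensional as a right $K$-space. If $x\ne0$, the simple ring $B$ embeds in a matrix ring over $K$, contrary to (a). So $M$ is torsion-free. Taking $M=D/B$ gives the first claim.

Now let $W\subset D$ have finite rank. Choose $w_1,\dots,w_r\in W$ with $W/\sum Rw_i$ torsion, and put $W'=B+\sum Bw_iB$. Since $D/W'$ is torsion-free, $W\subset W'$. So $W/(W\cap B)$ embeds in the finitely generated module $W'/B$. ∎

In particular $f$ determines $B$, and $B$ contains the centralizer of $f$ in $D$. In the setting of §2.3, the centralizer in $D$ of any $f\in K_0\setminus k$ is therefore $K_0$.

### 4.3. The pencil meets $Q$

**Lemma 4.4.** *For every $c\in k$, we have $N_c|_Q\ne0$.*

*Proof.* Suppose $N_c|_Q=0$. Then $N_c$ has no nonzero zero-dimensional quotient.

Let $b_1,\dots,b_r$ be a left $K$-basis of a finite-dimensional sub-bimodule of $B$. Let $A\in M_r(K)$ be the matrix of right multiplication by $f$. Then $p(A)$ is invertible for every nonzero polynomial $p$. The map
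$$\psi=(b_i):\mathcal D\to(\mathcal D/N)^{\oplus r}$$
satisfies $\psi f=A\psi$.

The sheaves $T_j=\psi(I_j)$ have rank zero and increase with $j\in\mathbb Z$. Since $H\cdot c_1(T_j)\geq0$, there is a $j$ with $c_1(T_j)=c_1(T_{j+1})$. The injection $A-c:T_j\to T_{j+1}$ then has zero-dimensional cokernel. This cokernel is a quotient of $N_c$, so it vanishes.

Thus $T_j\subset T_{j+1}$ have equal invariants and coincide. So $A$ preserves $T_j$. As $\operatorname{End}T_j$ is finite-dimensional, some invertible $p(A)$ kills $T_j$. Hence $T_j=0$, and every $b_i$ lies in $W_0$.

It follows that $B\subset W_0$. By Proposition 4.2, $B$ is a finitely generated torsion $R$-module, hence finite-dimensional over $K$. This contradicts (a). ∎

**Lemma 4.5.** *There is a generic point $\eta$ of $Q$ with $(N_c|_Q)_\eta=0$ for all $c\in k\cup\{\infty\}$. Moreover $\Delta\cdot Q>0$.*

*Proof.* For a lattice $I$, the sheaf $I|_Q$ is perfect of rank one, so it is invertible at the generic points of $Q$. Choose a smooth dense open $Q^\circ\subset Q_{\rm red}$ on which $I_0$ and $I_1$ restrict to line bundles. The maps $1,f:I_0\to I_1$ give sections $a,b$ of a line bundle on $Q^\circ$. They have no common zero, because $Z_0=0$.

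Suppose $a$ and $b$ are linearly dependent over $k$ on every component. Then $b-ca$ has no zero on $Q^\circ$ for almost all $c$. For each of the finitely many points $p\notin Q^\circ$, Lemma 3.2 gives $\operatorname{Hom}(N_c,\mathcal O_p)=0$ for almost all $c$. So some $N_c|_Q$ vanishes, contradicting Lemma 4.4. Hence $a$ and $b$ are independent on some component. Let $\eta$ be its generic point.

Next, only finitely many $N_c$ have a nonzero zero-dimensional subsheaf. To see this, take distinct $c_1,\dots,c_n$ and put $p=\prod(f-c_i)$. The map
$$\bigoplus_iN_{c_i}\cong\bigoplus_i(f-c_i)^{-1}I_1/I_0\longrightarrow p^{-1}I_n/I_0$$
is surjective, because the polynomials $p/(f-c_i)$ span $k[f]_{<n}$. Comparing invariants shows that it is bijective. If each $N_{c_i}$ has such a subsheaf, then $I_0$ lies in a lattice with the same $c_1$ and with $\chi\ge\chi(I_0)+n$. By (F4), $n$ is bounded.

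For almost all $c$, the cokernel $N_c|_Q$ of $g:\theta N_c\to N_c$ is zero-dimensional. The kernel has the same $c_1$, so it too is zero-dimensional, and it therefore vanishes for almost all $c$. For such $c$,
$$\Delta\cdot Q=\chi(N_c)-\chi(\theta N_c)=\operatorname{length}(N_c|_Q)>0.\qquad∎$$

**Lemma 4.6.** $\bigcap_nW_n=0$.

*Proof.* Let $\mathcal S$ consist of the rank-zero sheaves $T$ with $(T|_Q)_\eta=0$. It is closed under quotients and extensions. By (F1), for $T$ of rank zero the stalks of $T|_Q$ and $\ker g_T$ at $\eta$ have equal length. So $\mathcal S$ is also closed under subsheaves.

Since $\mathcal S$ contains the zero-dimensional sheaves, (F3) shows that every rank-zero sheaf $T$ has a finite length $\ell(T)$ modulo $\mathcal S$. For lattices $I,J$ put
$$[J:I]=\ell(J/(I\cap J))-\ell(I/(I\cap J)).$$
This index is additive and invariant under $D^\times$. So $\nu(w)=[I_0:wI_0]$ is a homomorphism $D^\times\to\mathbb Z$.

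By Lemma 4.5, $[I_{j+1}:I_j]=0$ and $\nu(f-c)=0$. Hence $[I_0:hI_j]=0$ for all $h\in K^\times$. On the other hand, $J|_Q\notin\mathcal S$ for every lattice $J$, so $[J:\theta^nJ]\ge n$ for $n\geq0$.

If $0\neq w\in W_{-n}$, then $whI_j\subset\theta^n(h'I_l)$ for some $h,h'\in K^\times$ and some $j,l$. Therefore $\nu(w)\ge n$, which cannot hold for all $n$. ∎

### 4.4. Proof of Theorem 4.1

Lemma 4.5 gives $\Delta\cdot Q>0$.

The module $\bigcup_nW_n$ has finite rank $\Delta^2$. By Lemma 4.3, $\overline W_{n-1}=\overline W_n$ for $n\gg0$. By Proposition 4.2, $\overline W_{-n-1}=\overline W_{-n}$ for $n\gg0$.

The torsion submodules of the $W_{-n}$ form a descending chain of modules of finite length, so they also stabilize. Hence $W_{-n}$ is independent of $n$ for $n\gg0$, and it is zero by Lemma 4.6. Its rank is $\Delta^2$, so $\Delta^2=0$. ∎

## 5. Proof of Theorem C

Suppose $X$ has an even blowdown structure with $m\ge2$. Let
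$$\Delta=ds+d'F-\sum m_ie_i$$
be nef, with $\Delta^2=0$ and $\Delta\cdot Q>0$. Then $d=\Delta\cdot F$, $d'=\Delta\cdot s$, $0\le m_i\le d$, and
$$\sum m_i^2=2dd',\qquad\sum m_i\le(2-2\gamma)d+2d'-1.\tag{5.1}$$

A root that meets $\Delta$ negatively is ineffective, so we may reflect in it if it is simple. The simple roots orthogonal to $F$ generate a finite Weyl group. Without changing $F$ or $\rho_0^*$, we can therefore arrange that
$$m_1\ge m_2\ge\cdots,\qquad m_1+m_2\le d.\tag{5.2}$$

**Lemma 5.1.** *If (5.2) holds and $d>0$, then $\gamma=0$ and $d'<d$.*

*Proof.* If $\gamma\ge1$, then $\sum m_i^2\le d\sum m_i<2dd'$, contradicting (5.1). If $\gamma=0$ and $d'\ge d$, then
$$\sum m_i^2\le m_1(m_1-m_2)+m_2\sum m_i\le d(d-2m_2)+m_2(2d+2d'-1).$$
The right side equals $d^2+m_2(2d'-1)$. Since $2m_2\le d$, it is less than $2dd'$, again contradicting (5.1). ∎

When $d'<d$, the root $s-F$ is ineffective, and reflecting in it replaces $d$ by $d'$. By induction we reach a blowdown structure with $\Delta\cdot F=0$. If $\gamma\ge1$, the original structure already has this property.

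**Lemma 5.2.** *If a pencil for $f$ has $\Delta\cdot F=0$, then $f$ is conjugate to an element of $K_0$ or $K_1$.*

*Proof.* The integer $l=-c_1(I_j)\cdot F$ is independent of $j$. For every line bundle $\mathcal L$ on the base curve,
$$\operatorname{Ext}^2(\rho_l^*\mathcal L,I_j)=\operatorname{Hom}(I_j,\theta\rho_l^*\mathcal L)^*=0,$$
because a nonzero map would have a cokernel with $c_1\cdot F=-2$. So $R^1\rho_{l*}I_j$ has rank zero.

By (F2), the rank of $R\rho_{l*}I_j$ depends only on $\operatorname{rk}I_j$ and $c_1(I_j)\cdot F$. It therefore equals the rank of $R\rho_{l*}\rho_l^*\mathcal O$, which is one. Hence the generic stalk of $\rho_{l*}I_j$,
$$U_j=\{w\in D:\ w\,\rho_l^*\mathcal O(-E)\subset I_j\text{ for some divisor }E\},$$
is a one-dimensional right $K_l$-space. Since $U_0+fU_0\subset U_1$, any $0\neq u\in U_0$ satisfies $u^{-1}fu\in K_l$. ∎

To prove Theorem C, first blow up so that $m\geq2$. Then apply Theorems 3.5 and 4.1, the reduction above, and Lemma 5.2. ∎

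## 6. Proof of Theorem A

A *model* of a skew field $D$ is a surface $X$ with an isomorphism $D(X)\cong D$, given up to inner automorphisms. An equivalence of models is an equivalence of categories that preserves rank and respects these isomorphisms. Write $X\sim X'$ if two models have equivalent iterated blowups. We must show that this always holds.

**Lemma 6.1.** *The relation $\sim$ is transitive.*

*Proof.* Consider the blowups of a model at two points $p$ and $p'$. If the points lie in different $\tau$-orbits, the two blowups have a common one-point blowup, by (F5).

Otherwise a power of $\theta$ carries $\mathcal O_p$ to $\mathcal O_{p'}$. Since $g_{\mathcal D}$ is invertible, $\theta$ is an equivalence of models. So the two blowups are equivalent.

Induction on the number of blowups shows that any two iterated blowups of one model have equivalent iterated blowups. Transitivity follows. ∎

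Let $X_0,X_0'$ be ruled surfaces, with the notation of §2.3. An isomorphism of bimodules $V'\to V$, over isomorphisms of the base fields, induces an isomorphism $S'\to S$. Hence it induces an isomorphism of function skew fields.

**Lemma 6.2.** *An isomorphism $\varphi:B'\to B$ with $\varphi(K_0')=K_0$ is induced by an isomorphism $V'\to V$.*

*Proof.* The two surfaces have the same type.

In the differential type, $\varphi$ maps $K_0'+K_0'\partial'$ onto $K_0+K_0\partial$. In the difference type, $\varphi(t')\in K_0^\times t^{\pm1}$, so $v\mapsto\varphi(v)$ or $v\mapsto\varphi(v)t$ maps $V'$ onto $V$. In both cases the induced isomorphism agrees with $\varphi$ on $K_0'$ and on the ratios $vw^{-1}$, which generate.

In the symmetric type, $B_1$ is the only simple sub-bimodule that generates $B$ over $K_0$. So $\varphi(B_1')=B_1$. The two actions of $K_0$ on $B_1\cong L$ are the inclusion and $s_1$, and their images generate $L$. Thus $\varphi|_{K_0'}$ extends to an isomorphism $\psi:L'\to L$ with $\psi s_1'=s_1\psi$ on $K_0'$.

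Then $\psi s_0'\psi^{-1}=s_0$ and $\psi s_1'\psi^{-1}\in\{s_1,s_1s_0\}$. The latter is an involution, so it equals $s_1$. Identify the two sets of data through $\psi$.

Now $\varphi$ fixes $K_0$ and multiplies $B_1\cong L$ by some $h\in L^\times$. The $K_0$-component of the product of $a,b\in B_1$ is $\operatorname{Tr}_0(a\,s_1(b))$. Hence $h\,s_1(h)=1$, and Hilbert's Theorem 90 gives $h=u/s_1(u)$.

Multiplication by $u$ on $V$ extends to $S$, acting by $u^{-1}$ on $S_{12}$ [R, §2]. The product of $v\in V$ and $w\in S_{12}$ has components $\operatorname{Tr}_0(vw)\in K_0$ and $v\,s_1(w)\in B_1$. So this automorphism agrees with $\varphi$ on $K_0+B_1$, and hence on $B$. ∎

**Lemma 6.3.** *If the function fields of $X_0'$ and $X_0$ are identified through an isomorphism $V'\to V$, then $X_0'\sim X_0$.*

*Proof.* Identify the base curves, and regard $\mathcal E$ and $\mathcal E'$ as subsheaves of $V$. Their intersection has finite colength in both. By Lemma 6.1 we may assume that $\mathcal E'\subset\mathcal E$ has colength one.

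This quotient is a point $p\in Q=\operatorname{Quot}(\mathcal E,1)$. By [R, Thm. 8.1], the blowup $\alpha:X_1\to X_0$ at $p$ has a second blowdown $\beta:X_1\to Y$, contracting $F-e$, where $Y$ is ruled with bimodule $\mathcal E'$. We check that the resulting identification of function fields is the one given by the inclusion $\mathcal E'\subset\mathcal E$.

By (F6), $\beta^*\rho_0^*=\alpha^*\rho_0^*$. Put $\alpha^!=\theta\alpha^*\theta^{-1}$. The fully faithful functors $\beta^*\rho_1^*$ and $\alpha^!\rho_1^*$ both take the line bundles on the curve onto the line bundles on $X_1$ with $c_1\in-s+e+\mathbb ZF$. So they differ by an isomorphism of curves and a twist. These operations do not change $Y$, so we may take the two functors to be equal.

For a line bundle $E$ on $X_0$ there is a nonsplit sequence
$$0\to\alpha^*E\to\alpha^!E\to\mathcal O_e(-1)\to0$$
[R, §6]. By (2.1) and Serre duality, $\operatorname{Ext}^1(\mathcal O_e(-1),\alpha^*E)=\operatorname{Hom}(E,\mathcal O_p)^*$, naturally in $E$. So restriction identifies $\operatorname{Hom}(\alpha^!\rho_1^*\mathcal L_1,\alpha^*\rho_0^*\mathcal L_0)$ with the maps $\rho_1^*\mathcal L_1\to\rho_0^*\mathcal L_0$ that vanish at $p$. These are the sections of $\mathcal L_0\otimes\mathcal E'\otimes\mathcal L_1^{-1}$.

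The two identifications thus agree on $K_0$ and on the ratios $vw^{-1}$, so they are equal. ∎

*Proof of Theorem A.* By Lemma 6.1 and (F6), we may assume that $X'=X_0'$ is ruled. Choose $f'\in K_0'\setminus k$. Then $f=\varphi(f')$ is a ruling function.

By Theorem C there is a ruled model $X_0\sim X$ such that $f$ is conjugate into $K_0$ or $K_1$. After shifting the index and composing $\varphi$ with an inner automorphism, we have $f\in K_0$.

Taking centralizers gives $\varphi(K_0')=K_0$, and Lemma 4.3 gives $\varphi(B')=B$. By Lemmas 6.2 and 6.3, $X_0'\sim X_0$. ∎

## 7. Proof of Theorem B

### 7.1. Part (4)

Take a ruled model with $K_0=K$, and let $\varphi$ be an automorphism. Apply §5 to $\varphi(f)$, where $f\in K\setminus k$. Since $\gamma\geq1$, the ruling never changes, so $\varphi(K)$ is conjugate to $K$. Thus every outer class is represented by an automorphism that preserves $K$, and hence $B$.

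These automorphisms form the group $\Omega_{K/k}\rtimes\operatorname{Aut}C$ or $K^\times\rtimes\Gamma$. Here $\omega\in\Omega_{K/k}$ sends a vector field $\xi$ to $\xi+\omega(\xi)$, and $h\in K^\times$ sends $t$ to $ht$.

An element of $D^\times$ that normalizes $K$ is $R$-torsion, as is its inverse. So it lies in $B^\times$, which is $K^\times$ or $K^\times t^{\mathbb Z}$. Dividing by the corresponding inner automorphisms gives the two formulas. ∎

### 7.2. Part (3)

A *quadratic transformation* is the isomorphism given by a common three-point blowup of two planes whose line classes satisfy $h'=2h-e_1-e_2-e_3$.

By Theorem A, the two given planes have equivalent iterated blowups. The equivalence sends the structure sheaf to a line bundle, by (F4). After twisting, and blowing up further if necessary, we have two odd blowdown structures on one surface. By (F6) they are connected by reflections in ineffective simple roots.

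The curve $Q$ is smooth and irreducible. So for every structure in this chain, the commutative Hirzebruch surface attached to $X_0$ is $\mathbb F_1$. Hence $X_0$ blows down to a plane [R, Thm. 8.6].

Reflection in $s-e_1$ or $e_i-e_{i+1}$ only reorders blowups over this plane. Reflection in $F-e_1-e_2$ changes the plane by a quadratic transformation. ∎

### 7.3. Parts (1) and (2)

Let $G$ be the group generated by the listed maps. Call $k(x)\subset D_q$ *standard*. In $D_1$, call both $k(x)$ and $k(z)$ standard, where $z=x\partial$. The ring $B$ of $k(z)$ is $k(z)[t^{\pm1}]$, with $t=x^{-1}$ and $tzt^{-1}=z+1$.

**Lemma 7.1.** *The stabilizer of a standard subfield lies in $G$.*

*Proof.* The stabilizer preserves $B$.

In $D_q$ it consists of the maps $(x,y)\mapsto(cx^{\pm1},h(x)y^{\pm1})$, with equal signs. These lie in $G$, because $G$ contains the scalings and elementary matrices generate $SL_2(\mathbb Z)$.

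For $k(x)\subset D_1$, it is generated by the maps $\partial\mapsto\partial+h(x)$ and the Möbius changes of variable. The first two families of generators give all affine changes of $x$. The third gives inversion.

For $k(z)$, it consists of the maps $(z,x)\mapsto(\pm z+c,h(z)x^{\pm1})$, with equal signs. The group $G$ contains:

- the scalings of $x$;
- the shifts of $z$, which come from $\partial\mapsto\partial+c/x$;
- the inversion $(z,x)\mapsto(-z,x^{-1})$;
- the Fourier transform $(z,x)\mapsto(-z-1,x^{-1}z)$.

Composing these gives $(z,x)\mapsto(z,(z+c)x)$ for every $c$, and hence the whole stabilizer. ∎

Call an even blowdown structure on a model of $D$ *good* if $K_0$ is a $G$-translate of a standard subfield.

**Lemma 7.2.** *Suppose a structure is good, $s-F$ is ineffective, and the curve $Q$ on $X_0$ has no component of class $s+2F$. Then the reflection in $s-F$ is good.*

*Proof.* We may assume $K_0$ is standard. By Lemma 7.1, we may apply its stabilizer freely.

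Normalize $\mathcal E$ so that $H^0(\mathcal E)=\operatorname{Hom}(\mathcal O(-s),\mathcal O)$. Since $s$ is the new fibre class, it is nef, and this space has dimension two. The new base field is generated by the ratio of the two elements of a basis.

*Difference type.* Let $i\ge j\geq0$ be the intersection numbers of $s$ with the two components of $\widehat Q$. These are the degrees of the invertible sheaf giving $\mathcal E$. We have $i+j\le s\cdot Q=2$, and by hypothesis $i\le1$.

Since $\chi(\mathcal E)=2$, the components meet in a scheme of length $i+j$. It lies in the fixed scheme of $\sigma$, which is $\{0,\infty\}$ for $k(x)$ and $2\cdot\infty$ for $k(z)$.

Normalize the coordinate and the generator $t$ of $B$ by the stabilizer. Up to a common right factor, the sections of $\mathcal E$ are then the elements $a+bt$, where $a,b$ are polynomials of degrees at most $i,j$ that agree on the intersection scheme up to a fixed unit. This gives the following bases, with $c,c'$ constants.

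| $(i,j)$ | $k(x)\subset D_q$ | $k(z)\subset D_1$ |
|---|---|---|
| $(0,0)$ | $\{1,\ t\}$ | $\{1,\ t\}$ |
| $(1,0)$ | $\{1+ct,\ x\}$ or $\{1,\ x+ct\}$ | $\{1,\ z+ct\}$ |
| $(1,1)$ | $\{1+ct,\ x(1+c't)\}$ | $\{1+ct,\ z(1+ct)+c't\}$ |

For the basis $\{1,x+ct\}$, replace $t$ by $xt$. In every case the ratio is then $t$, $xh(t)$ or $z+h(t)$, with $h$ rational. Each generates a $G$-translate of a standard subfield.

*Differential type.* Since $s-F$ is ineffective, $\operatorname{Hom}(\mathcal O(-s),\mathcal O(-F))=0$. So $\mathcal E\subset k(x)+k(x)\partial$ is free on its two sections as a left $\mathcal O$-module. It is also closed under commutators with $\mathcal O$.

Suppose some nonzero section has order zero. Normalize the basis to $\{1,\ a\partial+b\}$. The commutator condition makes $a\partial$ a regular vector field on $\mathbb P^1$. Up to the stabilizer, the ratio is $\partial$ or $cx\partial$.

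Otherwise the symbols of the two sections are independent. They are sections of a line bundle of degree $s\cdot\widehat Q_{\rm red}\le1$. After conjugating and applying the stabilizer, the basis is $\{\partial,\ x\partial+b\}$, and then $\mathcal E\cap k(x)=b\,\mathcal O(-\infty)$.

The commutators $[\partial,x]=1$ and $[x\partial+b,x^{-1}]=-x^{-1}$ show that $1/b$ is regular on all of $\mathbb P^1$. So $b$ is constant, and the ratio is $x+b\partial^{-1}$.

Each of $\partial$, $x\partial$ and $x+b\partial^{-1}$ generates a $G$-translate of a standard subfield. ∎

Now let $\varphi\in\operatorname{Aut}D$. Start from a ruled model with $K_0=k(x)$. Blow up until $m\ge2$ and $\varphi(x)$ has a free pencil of nef class $\Delta$. By Theorem 4.1, $\Delta^2=0$ and $\Delta\cdot Q>0$. Among the good structures on this surface, choose one with $d=\Delta\cdot F$ minimal, and arrange (5.2).

**Claim.** $d=0$.

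Suppose $d>0$. By Lemma 5.1, $d'<d$, so $s-F$ is ineffective. By minimality and Lemma 7.2, the curve $Q$ on $X_0$ has a smooth component $Y$ of class $s+2F$.

The ruling with fibre class $s$ is of symmetric type, because $Y\cdot s=2$. The ring $B$ of $\varphi(x)$ is not of symmetric type. So Lemma 5.2 gives $d'=\Delta\cdot s>0$.

The strict transform of $Y$ has class $s+2F-\sum_{i\in\Sigma}e_i$ for some set $\Sigma$. The rest of $Q$ is effective, of class $s-\sum_{i\notin\Sigma}e_i$. Hence
$$r:=\sum_{i\notin\Sigma}m_i\le d'.$$
Let $a\ge b$ be the two largest $m_i$ with $i\in\Sigma$, counting missing ones as zero. By (5.2), $a+b\le d$, and $m_i\le d-a$ for $i\notin\Sigma$. If $a+b\le d'$, then (5.1) gives
$$\begin{aligned}
2dd'=\sum m_i^2&\le(d-a)r+a(a-b)+b(2d+2d'-1-r)\\
&\le dd'+(a-b)(a-d')+b(2d-1)\\
&<2dd'.
\end{aligned}$$
The second line uses $r\le d'$ and $a+b\le d$. The third uses $a\le d'$, $2b\le d'$ and $d'>0$. This is absurd, so
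$$a+b>d'.$$

Each $s-e_i$ is effective, because $s$ is a fibre class. So $a\le d'$, and therefore $b>0$. Let $i<j$ be the first two elements of $\Sigma$, so that $m_i=a$ and $m_j=b$.

The class $A=s+2F-e_i-e_j$ is the strict transform of $Y$ on $X_j$. It has square $2$, so it is nef. Reflecting in roots $e_l-e_{l+1}$ that meet $A$ negatively, we move $i,j$ to positions $1,2$. Then $A\cdot(F-e_1-e_2)=-1$, so we may also reflect in $F-e_1-e_2$.

The resulting structure has the same $F$ and $K_0$, so it is good. Its section class $s'=s+F-e_1-e_2$ satisfies
$$\Delta\cdot s'=d+d'-a-b<d.$$
The strict transform of $Y$ meets $s'$ with intersection number one. Since $s'\cdot Q=2$, the curve $Q$ on the new $X_0$ has no component of class $s'+2F$. Lemma 7.2 now gives a good structure with fibre class $s'$. This contradicts the minimality of $d$ and proves the claim.

By Lemma 5.2, $\varphi(x)$ is conjugate into $K_0$, since $K_0$ and $K_1$ are conjugate for a good structure. Taking centralizers, $\varphi(k(x))$ is a $G$-translate of a standard subfield. In $D_1$ this subfield cannot be $k(z)$, whose ring $B$ has a different type. So some element of $G\varphi$ stabilizes $k(x)$, and $\varphi\in G$ by Lemma 7.1. ∎
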